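# The Batchelor–Green theory of flowing suspensions, derived from the many-sphere Stokes dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study inertialess rigid spheres carried by a Stokes flow, starting from random positions at small volume fraction $\phi$. No minimal gap is imposed, and the number of spheres may be as large as $\exp(\phi^{-\kappa})$. We prove that the pair correlation follows the Liouville equation of Batchelor and Green, and we determine the density, bulk stress and velocity up to $o(\phi^2)$. In pure straining flow the result holds up to times of order $\log(1/\phi)$. On this time scale the particle system reaches the Batchelor–Green pair distribution and their steady viscosity $1+\frac52\phi+c_{BG}\phi^2$.

## 1. Introduction

### 1.1 The problem and previous results

Batchelor and Green [1, 2] computed the stress in a suspension of spheres to order $\phi^2$. Their theory has two parts. The *static* part expresses the stress through the pair correlation. The *dynamic* part predicts the pair correlation that the flow creates. For pure strain, the two together give their coefficient $7.6$, later re-evaluated numerically as about $6.9$ (see [15]).

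The static part has been justified. Gérard-Varet and Hillairet [8] treated well-separated spheres. Gérard-Varet [7] treated hard-core processes with a fixed minimal gap, and Duerinckx and Gloria [5] obtained expansions to all orders. In these works the law of the particles is prescribed. The same is true of the recent derivation of Batchelor's sedimentation formula [6]. The dynamic part is explicitly left aside in [7], and [5] calls the analysis of the steady flow-induced microstructure "a fully open problem".

For moving particles, the most accurate results we know are those of Höfer and Schubert [12] and Duerinckx [4]. They capture Einstein's correction of order $\phi$ for $N$ well-separated particles with $\phi\log N\ll1$, so that close encounters never occur. Mecherbet [13] treats the sedimentation of prepared pairs. As explained in [4, 11], a model involving only the one-particle density cannot reach the next order.

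We derive the dynamic theory at order $\phi^2$, including its steady state, from the exact equations of motion.

### 1.2 The particle system

The spheres have radius $1$ and volume $b=4\pi/3$, and the viscosity is $1$. We write $D$ for the symmetric gradient and $\mathrm{Sym}_0$ for the symmetric trace-free matrices. A vector field on $\mathbb R^3$ is *admissible* if it is smooth and divergence free, with bounded derivatives of every order $\ge1$. Set $f^L(x)=Lf(x/L)$.

Fix a smooth ambient flow $v(t,x)$, admissible uniformly in $t\geq0$. Given disjoint closed unit balls $B_i$ with centres $x_i$, the velocity is $u=v^L+w$. Here $w\in\dot H^1(\mathbb R^3)$ is divergence free and, with $\sigma=2Dw-p\,\mathrm{Id}$,

$$
\begin{gathered}
-\Delta w+\nabla p=0\ \text{ outside }\textstyle\bigcup B_i,\qquad Du=0\ \text{ in }B_i,\\
\int_{\partial B_i}\sigma n=\int_{\partial B_i}(x-x_i)\times\sigma n=0,\qquad \dot x_i=u(x_i).
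\end{gathered}\tag{1}
$$

For $v=Ex$ this is the system of [7], with the spheres allowed to move. In general, the ambient flow is driven by the body force $-\Delta v^L$. Solutions are global (Lemma 6).

Fix $0\le\rho^\circ\in C_c^\infty(\mathbb R^3)$. The initial centres form a hard-core Poisson process. We take a Poisson process of intensity
$$b^{-1}\big(\phi\rho^\circ+8\phi^2(\rho^\circ)^2\big)(x/L)$$
and delete every point that has another point within distance $2$. The quadratic term compensates for the deletion.

Extend $p$ by zero in the balls. The distribution $-\Delta w+\nabla p$ is then supported in the balls. For admissible $\zeta$, define the *particle stress*
$$\mathcal S_t(\zeta)=-L^{-3}\,(-\Delta w+\nabla p)(\zeta^L).$$
For $\zeta=E'x$ with $E'\in\mathrm{Sym}_0$, this is $L^{-3}$ times the total stresslet contracted with $E'$, as in [2, 7].

### 1.3 The limit equations

Consider two spheres alone in a linear flow $\Gamma x$, where $\Gamma$ is trace free with symmetric part $E$. Put $r=x_2-x_1$, $s=|r|$, $e=r/s$ and $h=s-2$. By linearity and $O(3)$ symmetry,

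$$\dot r=V_\Gamma(r)=\Gamma r-\big[\mathcal A(s)\,e\otimes e+\mathcal B(s)(\mathrm{Id}-e\otimes e)\big]Er \tag{2}$$

for two scalar functions $\mathcal A,\mathcal B$. Write the total stresslet of the pair as $10b(\mathrm{Id}+\mathbb J(r))E$; see (13). The mean of the operator $\mathbb J$ over $|r|=s$ is a scalar $J(s)$.

Let $\Xi_t$ be the flow of $v$. Let $R_t^\xi$ be the flow of (2) on $\{|r|>2\}$, with $\Gamma(t)=\nabla v(t,\Xi_t\xi)$. Define $g(t,\Xi_t\xi,r)\,dr$ as the image of Lebesgue measure under $R^\xi_t$. Thus $g$ solves the Batchelor–Green equation

$$(\partial_t+v\cdot\nabla_x)g+\operatorname{div}_r(g\,V_{\nabla v})=0,\qquad g|_{t=0}=1. \tag{3}$$

Set

$$\mu_2(t,x)=\frac52\,\mathrm{Id}+\frac{15}{8\pi}\lim_{R\to\infty}\int_{2<|r|<R}\mathbb J(r)\,g(t,x,r)\,dr. \tag{4}$$

The macroscopic model for the velocity $U$ and the local volume fraction $\rho$ is

$$-\operatorname{div}\big[2(1+\tfrac52\rho+\rho^2\mu_2)DU\big]+\nabla p=-\Delta v,\quad \operatorname{div}U=0,\quad \partial_t\rho+U\cdot\nabla\rho=0. \tag{5}$$

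We use its second-order expansion, $U=v+\phi v_1+\phi^2v_2$ and $\rho=\phi\rho_0+\phi^2\rho_1$. The coefficients are defined by

$$
\begin{gathered}
(\partial_t+v\cdot\nabla)\rho_0=0,\qquad(\partial_t+v\cdot\nabla)\rho_1=-v_1\cdot\nabla\rho_0,\qquad(\rho_0,\rho_1)|_{t=0}=(\rho^\circ,0),\\
-\Delta v_k+\nabla p_k=\operatorname{div}\Sigma_k,\qquad\operatorname{div}v_k=0,\qquad v_k\in\dot H^1,\\
\Sigma_1=5\rho_0Dv,\qquad\Sigma_2=5\rho_1Dv+5\rho_0Dv_1+2\rho_0^2\mu_2Dv .
\end{gathered}\tag{6}
$$

### 1.4 Results

Let $\Lambda=1+\sup|\nabla v|$. We let $\phi\to0$ with

$$\phi^{-2}\le L\le\exp(\phi^{-\kappa}), \tag{7}$$

in either of two regimes:

- **(F)** $v$ is arbitrary and $T<\infty$ is fixed.
- **(S)** $v=Ex$ with $0\ne E\in\mathrm{Sym}_0$, and $T=\frac{\kappa}{10\Lambda}\log\frac1\phi$.

We write $X=o_{\mathbb P}(a)$ if, for each $\varepsilon>0$, $\mathbb P(|X|>\varepsilon a)\to0$ uniformly in $t\in[0,T]$ and in $L$ satisfying (7).

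**Theorem 1.** *There is an absolute constant $\kappa>0$ such that the following holds in both regimes. Let $\psi\in C_b^\infty(\mathbb R^3)$, $k\in C_c^1(\mathbb R^6)$ and $F\in C_c^\infty(\mathbb R^3;\mathbb R^3)$, and let $\zeta$ be admissible. At time $t$:*

*(a) Density:*
$$\frac b{L^3}\sum_i\psi(x_i/L)=\int(\phi\rho_0+\phi^2\rho_1)\psi+o_{\mathbb P}(\phi^2).$$

*(b) Pair correlation:*
$$\frac{b^2}{L^3}\sum_{i\ne j}k(x_i/L,\,x_j-x_i)=\phi^2\iint_{|r|>2} k\,\rho_0^2\,g\,dx\,dr+o_{\mathbb P}(\phi^2).$$

*(c) Stress:*
$$\mathcal S_t(\zeta)=\int(\phi\Sigma_1+\phi^2\Sigma_2):D\zeta+o_{\mathbb P}(\phi^2).$$

*(d) Velocity:*
$$\int F\cdot\big(L^{-1}u(t,Lx)-v-\phi v_1-\phi^2v_2\big)\,dx=o_{\mathbb P}(\phi^2).$$

The steady pair distribution and the coefficient of Batchelor and Green are

$$q(s)=\frac1{1-\mathcal A(s)}\exp\int_s^\infty\frac{3(\mathcal B-\mathcal A)}{1-\mathcal A}\frac{ds'}{s'},\qquad c_{BG}=\frac52+\frac{15}2\int_2^\infty J(s)q(s)s^2\,ds. \tag{8}$$

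Their use depends on properties of $\mathcal A$ and $\mathcal B$ that are traditionally read from numerical tables and formal asymptotics. We prove the properties we need.

**Theorem 2.** *For all $s>2$, $\mathcal A(s)<1$ and $|\mathcal B(s)|\le0.94$. The function $q(|r|)-1$ is integrable on $\{|r|>2\}$, the limit (4) exists, and*

$$\mu_2(t,\Xi_t\xi)=c_{BG}\,\mathrm{Id}-\frac{15}{8\pi}\int_{|r|>2}(q(|r|)-1)\,\mathbb J(R_t^\xi r)\,dr. \tag{9}$$

*If $v=Ex$ with $0\neq E\in\mathrm{Sym}_0$, then $g\,dr\to q\,dr$ vaguely and $\mu_2\to c_{BG}\mathrm{Id}$ as $t\to\infty$. For every steady linear flow, including simple shear, the time averages of $\mu_2$ converge.*

**Corollary 3.** *In regime (S), let $t=t(\phi)\le T$ tend to infinity. Then Theorem 1 holds with $g$ replaced by $q$ and $\mu_2$ by $c_{BG}\mathrm{Id}$. That is, the particle system has effective viscosity $1+\frac52\rho+c_{BG}\rho^2$ up to $o(\phi^2)$.*

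Unlike the static results, Theorem 1 does not cover $L\to\infty$ at fixed $\phi$. That limit contains arbitrarily long chains of almost touching spheres, whose dynamics we cannot control. Clusters of diverging size do occur in the range (7). We neither use nor certify a decimal value of $c_{BG}$.

The main idea is as follows. A cluster of $n$ spheres disturbs the flow by an amount polynomial in $n$, whatever its gaps. Consequently, the field that moves the centres is Lipschitz up to an additive error much smaller than the mean interparticle distance. This propagates bounds on cluster sizes and on the number of triples, with no need for a stability estimate inside clusters. Only isolated pairs have to be followed accurately.

## 2. Stokes estimates

We use the projection formulation familiar from the method of reflections [10]. Let $\mathcal H$ be the space of divergence-free fields in $\dot H^1(\mathbb R^3)$, with
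$$\langle z,z'\rangle=\int\nabla z:\nabla z'=2\int Dz:Dz'.$$
Let $G$ be the Oseen tensor. Write $\bar z(x)$ for the mean of $z$ over $B(x,1)$, and $\langle x\rangle=1+|x|$.

For a set $I$ of balls, let $\mathcal R_I$ be the orthogonal complement of the fields that are rigid on each ball of $I$. Let $P_I$ be the orthogonal projection onto $\mathcal R_I$. Elements of $\mathcal R_I$ solve the Stokes equations outside these balls.

Among the fields $z\in\mathcal H$ with $Dz=Df$ on the balls of $I$, the field $P_If$ has least norm and is the only one in $\mathcal R_I$. This also defines $P_If$ when $f$ is merely smooth and divergence free near those balls. If $P$ is the projection for all the balls, then

$$w=-Pv^L,\qquad\dot x_i=\bar u(x_i),\qquad\mathcal S_t(\zeta)=L^{-3}\langle Pv^L,P\zeta^L\rangle. \tag{10}$$

For $E\in\mathrm{Sym}_0$, set
$$W(x)E=-\frac3{8\pi}\frac{(x\cdot Ex)x}{|x|^5},\qquad K(x)E=D(W(x)E).$$
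Then $W*\Sigma$ is the Stokes flow with force $\operatorname{div}\Sigma$. The kernel $K$ is even, homogeneous of degree $-3$, and has zero mean on spheres.

For the unit ball $B_0$ at the origin, the classical solution $\Phi_E=-P_0(Ex)$ equals $-Ex$ in $B_0$. Outside, it equals
$$-\tfrac52(x\cdot Ex)x\,(|x|^{-5}-|x|^{-7})-|x|^{-5}Ex.$$
Its normal stress jumps by $5En$ across the sphere, so

$$\Phi_E=W*(5E1_{B_0}),\qquad\langle\Phi_E,z\rangle=-5\int_{B_0}E:Dz. \tag{11}$$

By isotropy, the distributional symmetric gradient of $W$ is $\mathrm{p.v.}\,K$ plus a scalar multiple of the Dirac mass. Since $D\Phi_E(0)=-E$, (11) determines the scalar:

$$D(W*\Sigma)=\mathrm{p.v.}\,K*\Sigma-\tfrac15\Sigma. \tag{12}$$

Finally, $\mathbb J$ is defined by

$$\langle P_{\{1,2\}}(Ex),P_{\{1,2\}}(E'x)\rangle=10b\,(\mathrm{Id}+\mathbb J(r))E:E'. \tag{13}$$

**Lemma 4 (bounds independent of the gaps).** *Let $I$ consist of $n$ balls, and let $\delta(x)=\min_{i\in I}|x-x_i|$. If $f$ is smooth and divergence free on $\{\delta\le4n\}$, then*
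$$\|P_If\|\le Cn^4\sup_{\delta\le4n}|\nabla f|.$$
*For $z\in\mathcal R_I$ and $k=0,1$,*
$$|\nabla^k\bar z(x)|\le Cn^4\|z\|\langle\delta(x)\rangle^{-2-k}\quad\text{for all }x.$$
*The same bound holds for $\nabla^kz(x)$ when $\delta(x)\ge8n$.*

*Proof.* Start with the closed balls of radius $2$ about the centres. Whenever two of them intersect, replace them by a ball that contains both and has the sum of their radii. We end with disjoint balls $B(c_a,R_a)\subset\{\delta\le4n\}$, with $\sum R_a=2n$. Each $B_i$ lies in some $\overline{B(c_a,R_a-1)}$.

On $B(c_a,R_a)$ we have $f-f(c_a)=\operatorname{curl}\Psi_a$, where
$$\Psi_a(c_a+x)=\int_0^1\tau\,\big(f(c_a+\tau x)-f(c_a)\big)\times x\,d\tau .$$
Let $\chi_a$ cut off in the outer layer of width $1$. The field $\sum\operatorname{curl}(\chi_a\Psi_a)$ has symmetric gradient $Df$ on the unit balls. Its gradient on $B(c_a,R_a)$ is at most $CR_a^2\sup|\nabla f|$. Its norm is therefore at most $Cn^{7/2}\sup|\nabla f|$, which proves the first bound.

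For $z\in\mathcal R_I$ we have $\int z\cdot F=\langle z,P_I(G*F)\rangle$. Let $F$ tend to a Dirac mass at $x$, or to a derivative of one, and apply the first bound. This gives the decay for $\delta(x)\ge8n$. At smaller distances, use $|\bar z|+|\nabla\bar z|\le C\|z\|$. ∎

In particular, $|\mathbb J|\le C$ and $|V_\Gamma(r)-\Gamma r|\le C|\Gamma|$ up to contact.

**Lemma 5.** *The velocities in (1) depend smoothly on the positions of disjoint balls. For two balls, there is an absolute exponent $p$ such that*
$$|\mathcal B'|+|\nabla\mathbb J|\le C(1+h^{-p}),\qquad|\nabla V_\Gamma|\le C|\Gamma|(1+h^{-p}).$$
*As $s\to\infty$,*
$$\mathcal A=5s^{-3}+O(s^{-5}),\qquad\mathcal B=O(s^{-5}),\qquad\mathbb J(r)=5bK(r)+O(s^{-4}).$$

*Proof.* We have $Pf=\sum z_i$ if the fields $z_i\in\mathcal R_{\{i\}}$ solve
$$z_i+\sum_{j\ne i}P_iz_j=P_if.$$
This system is symmetric, with quadratic form $\|\sum z_j\|^2$.

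Let $h$ be the smallest gap. Cutting off a local $H^2$ vector potential of $z_i$ gives $\tilde z_i\in\mathcal H$ that equals $z_i$ on $B_i$, vanishes on the other balls, and satisfies $\|\tilde z_i\|\le C(1+h^{-2})\|z_i\|$. Since $\|z_i\|^2=\langle\sum z_j,\tilde z_i\rangle$, the system is coercive. For two balls, its inverse has norm at most $C(1+h^{-4})$.

Translate each $\mathcal R_{\{i\}}$ to the origin. The off-diagonal entries become the operators $z\mapsto P_0[z(\cdot-r)]$. By interior regularity and Lemma 4, these are smooth in $|r|>2$. Their $k$-th derivatives are polynomially bounded in $1/h$ and are $O(s^{-3-k})$ at infinity. This proves the smoothness and the derivative bounds.

For two distant balls, the Neumann series gives $z_i=-\Phi_E(\cdot-x_i)+O(s^{-3})$ in $\mathcal R_{\{i\}}$. Its next term, together with (11), gives
$$10b\,\mathbb J E:E'=10\int_{B(r,1)}D\Phi_E:E'+O(s^{-6})=50b^2K(r)E:E'+O(s^{-4}).$$

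A uniform force on $\partial B_i$ generates a field that is constant on $B_i$. Hence $z_i$ has zero mean on $\partial B_i$. So $\dot x_2-\Gamma x_2$ is the mean of $-z_1$ on $\partial B_2$, which is $5bW(r)E+O(s^{-4})$. The same computation for the first ball yields
$$V_\Gamma-\Gamma r=-5s^{-5}(r\cdot Er)r+O(s^{-4}).\qquad∎$$

The next lemma uses the multiplier method for excluding collisions; see Hillairet and Sabbagh [9]. We include a proof because we need the quantitative form. Write $h_{ij}=|x_i-x_j|-2$.

**Lemma 6.** *Let $X_*$ be a finite configuration of non-overlapping balls whose set $\mathcal C$ of touching pairs is nonempty. For all disjoint configurations near $X_*$,*

$$\Big|\sum_{\{i,j\}\in\mathcal C}\omega(h_{ij})\dot h_{ij}\Big|\le C\sum_{\{i,j\}\in\mathcal C}|\log h_{ij}|^{1/2}, \tag{14}$$

*for a function $\omega(h)\asymp1/h$. The constants depend on $X_*$ and the ambient flow. Consequently, solutions of (1) are global and have no collisions.*

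*Proof.* We construct a test field equal to the constant $x_i$ on each $B_i$.

For a pair in $\mathcal C$ with gap $h$, use coordinates $(x',x_3)$ centred at its midpoint $c_{ij}$, with $e_3$ pointing to $x_i$. Near $c_{ij}$ the fluid occupies
$$|x_3|<H:=h/2+1-\sqrt{1-|x'|^2}.$$
There set $\Theta_{ij}=\frac32(x_3/H)-\frac12(x_3/H)^3$. Extend it by $1$ on $B_i$ and by $-1$ on $B_j$.

Fix a small $\delta>0$, and call $\{|x'|<\delta,\ |x_3|<H\}$ the neck. Let $\eta_{ij}$ be a cutoff equal to $1$ on $B(c_{ij},2\delta)$ and supported in $B(c_{ij},3\delta)$. Let $\tilde\chi_i$ be a cutoff equal to $1$ on $B_i$. Choose its support so close to $B_i$ that it meets other balls only within the sets $B(c_{ij},2\delta)$. Define

$$\chi_i=\Big(1-\sum_j\eta_{ij}\Big)\tilde\chi_i+\sum_j\eta_{ij}\frac{1+\Theta_{ij}}2,\qquad a_i=\frac12x_i\times x-\frac12\sum_j\nabla\big(\eta_{ij}\,(x_i\times c_{ij})\cdot x\big).$$

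The compactly supported field $\psi=\operatorname{curl}\sum\chi_ia_i$ equals $x_i$ on $B_i$. Outside the necks, it and its gradient are bounded uniformly in the gaps. In a neck,
$$\psi=c_{ij}+(1+\tfrac h2)\big(-\tfrac12x'\partial_3\Theta,\ \Theta+\tfrac12x'\cdot\nabla'\Theta\big).$$
Thus $\partial_3\psi'=\frac32(1+\frac h2)x'x_3H^{-3}$. Since $|x'|^2\le2H$, all other entries of $\nabla\psi$ are $O(1/H)$. Their $L^2$ norm on the neck is therefore $O(|\log h|^{1/2})$. Also, $\psi$ is bounded in $L^1$.

Because $\langle w,\psi\rangle=0$,
$$\int\nabla u:\nabla\psi=-\int\Delta v^L\cdot\psi=O(1).$$
By Lemma 4, $\nabla u$ is bounded in $L^2_{loc}$. To obtain (14), it remains to compute $\int\partial_3u'\cdot\partial_3\psi'$ over a neck.

Integrate by parts in $x_3$. The boundary terms vanish after integration over circles $|x'|=\tau$, because $u$ is rigid on each ball. By incompressibility, the outward flux of $u$ through $\{|x'|=\tau,\ |x_3|<H\}$ is $-\pi\tau^2\dot h$. The integral therefore equals $\omega(h)\dot h$, where
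$$\omega(h)=\frac{3\pi}2\Big(1+\frac h2\Big)\int_0^\delta\frac{\tau^3}{H(\tau)^3}\,d\tau\asymp\frac1h.$$
This proves (14).

By Lemma 4, the centres have a limit $X_*$ at any finite maximal time of existence. By Lemma 5, $X_*$ must contain a contact. Near that time, the quantity
$$Y=\sum_{\mathcal C}\int_{h_{ij}}^1\omega\asymp\sum_{\mathcal C}|\log h_{ij}|$$
satisfies $|\dot Y|\le CY^{1/2}$. It stays bounded, which is a contradiction. ∎

Applying this forward and backward in time shows that $R^\xi_t$ is a diffeomorphism of $\{|r|>2\}$.

## 3. Two spheres: proof of Theorem 2

In Lemmas 7 and 8 the centres are $\pm\frac s2e_3$, and $x=(x_1,x_2,x_3)=(x',x_3)$ denotes coordinates.

**Lemma 7.** $|\mathcal B(s)|\le0.94$.

*Proof.* Take $E=e_1\otimes e_3+e_3\otimes e_1$. Let $\mathcal L(z)$ be the mean of $z\cdot e_1$ on the upper sphere minus its mean on the lower sphere. By (2), $\mathcal L(P(Ex))=s\mathcal B$.

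Each of the two means is a functional on $\mathcal H$ of squared norm $1/(6\pi)$, by Stokes' drag law. Their inner product is positive because $G_{11}>0$. Hence $\|\mathcal L\|^2\le1/(3\pi)$.

Suppose $z_*\in\mathcal H$ equals $2x_1e_3$ on both balls. Then $Pz_*=P(Ex)$ and $\mathcal L(z_*)=0$. Since $2P-\mathrm{Id}$ is an isometry,
$$s|\mathcal B|=|\mathcal L(Pz_*-\tfrac12z_*)|\le\tfrac12\|\mathcal L\|\,\|z_*\|.$$
This is the hypercircle argument of Prager and Synge.

To construct $z_*$, start from
$$z_0=-\Phi_E+(x_1e_3-x_3e_1)\min(1,|x|^{-3}).$$
It equals $2x_1e_3$ on the unit ball. Its two terms are orthogonal, so $\|z_0\|^2=\frac{40\pi}3+8\pi=\frac{64\pi}3$. On the plane $x_3=0$ outside the ball,
$$z_0=x_1(|x'|^{-5}+|x'|^{-3})e_3.$$

Cut $z_0$ along this plane, move the two halves by $\pm\frac s2e_3$, and fill the slab between them with $z_0(x',0)$. The resulting field $z_*$ is continuous and divergence free, and it equals $2x_1e_3$ on both balls. The energy of the slab per unit thickness is
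$$4\pi+\pi\int_1^\infty(17\tau^{-9}+18\tau^{-7}+5\tau^{-5})\,d\tau=\frac{83\pi}8 .$$
Therefore, for $s\geq2$,
$$\mathcal B^2\le\frac1{12s^2}\Big(\frac{64}3+\frac{83s}8\Big)\le\frac{505}{576}<0.94^2.\qquad∎$$

**Lemma 8.** *We have $\mathcal A<1$. For $h\le\frac12$,*
$$ch^6\le1-\mathcal A\le Ch|\log h|^{1/2}.$$

*Proof.* Take $E=\operatorname{diag}(-\frac12,-\frac12,1)$. Then $\dot h=s(1-\mathcal A)$, so (14) gives the upper bound.

Let $\psi\in\mathcal H$ be the Stokes flow equal to $\pm e_3$ on the two balls. Let $F$ be its force distribution, and put $\gamma=\int F\cdot Ex$. By symmetry, $w=\frac s2(1-\mathcal A)\psi-Ex$ on the balls. The identity $\langle w,\psi\rangle=0$ becomes
$$\tfrac s2(1-\mathcal A)\|\psi\|^2=\gamma.$$

The total force vanishes, and the trace-free first moment of $F$ is $\frac23\gamma E$. Hence $\psi=-\frac23\gamma W(x)E+O(|x|^{-3})$. The stream function of $\psi$, which equals $\pm\frac12|x'|^2$ on the balls, therefore satisfies
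$$\Psi=\frac{\gamma}{8\pi}\frac{|x'|^2x_3}{|x|^3}+o(1)\quad\text{at infinity}.$$

We compute $\gamma$ from the classical solution of Stimson and Jeffery [14]; see [3] for this boundary condition. Put $s=2\cosh\alpha$ and use the coordinates
$$(|x'|,x_3)=\frac{\sinh\alpha\,(\sin\theta,\sinh\tau)}{\cosh\tau-\cos\theta},$$
in which the spheres are $\tau=\pm\alpha$. With $\mathsf P_n$ the Legendre polynomials,
$$\Psi=(\cosh\tau-\cos\theta)^{-3/2}\sum_{n\ge1}U_n(\tau)\,(\mathsf P_{n-1}-\mathsf P_{n+1})(\cos\theta).$$
Here $U_n$ is a combination of $\sinh a\tau$ and $\sinh a'\tau$, where $a=n-\frac12$ and $a'=n+\frac32$. At $\tau=\alpha$ it has the same value and derivative as the corresponding coefficient of $\frac12|x'|^2$, which is
$$\frac{\sqrt2\,n(n+1)\sinh^2\alpha}{4(2n+1)}\Big(\frac{e^{-a\tau}}a-\frac{e^{-a'\tau}}{a'}\Big).$$
The series and its derivatives converge geometrically. Letting $\tau=\theta\to0$ gives
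$$\gamma=8\sqrt2\,\pi\sum_{n\geq1}(2n+1)U_n'(0).$$

The boundary data satisfy $U_n(\alpha)>0>U_n'(\alpha)$. Use the basis
$$\sigma_1=a^{-1}\sinh a\tau,\qquad \sigma_2=(a')^{-1}\sinh a'\tau-\sigma_1.$$
For $\tau>0$, the functions $\sigma_2$, $\sigma_2'$ and $(\sigma_2/\sigma_1)'$ are positive. Since $\sigma_1'(0)=1$ and $\sigma_2'(0)=0$,
$$U_n'(0)=\frac{U_n\sigma_2'-U_n'\sigma_2}{\sigma_1\sigma_2'-\sigma_1'\sigma_2}(\alpha)>0 .$$
Thus $\gamma>0$ and $\mathcal A<1$.

For $h\le\frac12$, the term $n=1$ gives $\gamma\ge c\alpha^4\ge c'h^2$. The cutoff used in Lemma 5 gives $\|\psi\|\le Ch^{-2}$. The lower bound follows. ∎

*Proof of Theorem 2.* Following the integration of the pair trajectories in [1, 2], set
$$\lambda(s)=s\exp\int_s^\infty\frac{\mathcal B-\mathcal A}{1-\mathcal A}\frac{ds'}{s'},\qquad Y(r)=\lambda(s)e.$$
Then

$$\frac{\lambda'}\lambda=\frac{1-\mathcal B}{s(1-\mathcal A)}>0,\qquad(1-\mathcal B)\,q\,s^2=\lambda^2\lambda',\qquad\lambda\le Ce^{-c|\log h|^{1/2}}\ \ (h\le\tfrac12). \tag{15}$$

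The last bound follows by integrating the first identity and using Lemmas 7 and 8.

Thus $y=Y(r)$ is a diffeomorphism of $\{|r|>2\}$ onto $\mathbb R^3\setminus\{0\}$, with $dy=(1-\mathcal B)q\,dr$. Since $1-\mathcal B\ge0.06$, the function $q$ is integrable near contact. At infinity, the terms of order $s^{-3}$ in $\log q$ cancel by Lemma 5, so $q-1=O(s^{-5})$. Hence $q-1\in L^1$.

A direct computation gives, for every $\Gamma$,
$$\operatorname{div}(qV_\Gamma)=\big[s^{-2}(s^3(1-\mathcal A)q)'-3(1-\mathcal B)q\big]\,e\cdot Ee=0.$$
So $R^\xi_t$ preserves $q\,dr$, and $(g-q)\,dr$ is the image of $(1-q)\,dr$. Since $K$ has zero spherical mean, $J=O(s^{-4})$. This proves that (4) exists and equals (9). It also gives

$$\|g(t,x,\cdot)-1\|_{L^1}\le2\|q-1\|_{L^1}. \tag{16}$$

For $\Gamma=E$, equations (2) and (15) give

$$\dot y=\beta(y)Ey,\qquad\beta(Y(r)):=1-\mathcal B(s)\in[0.06,2]. \tag{17}$$

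Thus the motion is a time change of $e^{tE}$. A nonzero $E\in\mathrm{Sym}_0$ has a positive eigenvalue, so $|R_tr|\to\infty$ for almost every $r$. Dominated convergence with respect to $|1-q|\,dr$ gives both limits.

For any constant $\Gamma$, apply von Neumann's ergodic theorem to $\mathbb J\in L^2(q\,dr)$. The time averages of $\mathbb J\circ R_t$ converge in $L^2(q\,dr)$. Being uniformly bounded, they also converge in $L^1(|1-q|\,dr)$. Now use (9). ∎

## 4. Control of the many-sphere dynamics

Set
$$m=\phi^{-\kappa},\qquad\ell=\phi^{-1/10},\qquad d=\phi^{-1/3},\qquad M=\phi^2L^3,\qquad x_{ij}=x_j-x_i .$$
The length $d$ is the typical interparticle distance, and $M$ is the typical number of close pairs. In both regimes, for small $\phi$,
$$\log L\le m,\qquad e^{10\Lambda T}\le m.$$

We write $X\preceq Y$, or $X=O^*(Y)$, if $|X|\le Cm^pY$. The exponent $p$ is absolute; in particular, it does not depend on $\kappa$. The constant $C$ does not depend on $\phi$, $L$ or $t$. Only finitely many exponents occur, and **we fix $\kappa$ so small that $m^p\le\ell^{1/2}$ for all of them.** Factors of $T$ and $e^{\Lambda T}$, and the first two derivatives of the flow of $v$, are $\preceq1$.

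Let $\mathcal G$ be the event that every ball of radius $d$ contains at most $m^2$ of the initial Poisson points. To check this it suffices to test $CL^3$ balls of radius $2d$, each with a Poisson count of bounded mean. Therefore
$$\mathbb P(\mathcal G^c)\le Ce^{3m-m^2}\to0.$$
We work on $\mathcal G$ from now on. There the number of points satisfies $N\preceq\phi L^3$.

Call a configuration of these spheres *sparse* if each ball of radius $d$ contains at most $m^3$ centres. Summing over dyadic shells up to radius $L$, and using the bound on $N$ beyond that radius, gives for every $x$

$$\sum_{j:\,|x-x_j|\ge R}|x-x_j|^{-3}\preceq R^{-3}\quad(1\le R\le d),\qquad\sum_j\langle x-x_j\rangle^{-2}\preceq\phi L. \tag{18}$$

Join two centres if their distance is at most $\ell$, and call the connected components *clusters*. In a sparse configuration each cluster has at most $m^3$ elements. Otherwise it would contain a connected set of $\lfloor m^3\rfloor+1$ centres, of diameter at most $m^3\ell<d$.

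For a cluster $I$, put $\theta_I=\sum_{i\in I,\,j\notin I}|x_{ij}|^{-3}$. By (18), $\theta_I\preceq\ell^{-3}$.

**Lemma 9.** *For a sparse configuration, $Pv^L=\sum_Iz_I$, where the sum is over clusters, $z_I\in\mathcal R_I$, and*

$$\|z_I\|\preceq1,\qquad\|z_I-P_Iv^L\|\preceq\theta_I. \tag{19}$$

*Moreover, for all $x,y$,*

$$|\bar w(x)|\preceq\phi L,\qquad|\bar w(x)-\bar w(y)|\preceq1+|x-y|/d. \tag{20}$$

*Proof.* For distinct clusters, the two parts of Lemma 4 give

$$\|P_IP_{I'}\|\preceq\max_{i\in I,\,j\in I'}|x_{ij}|^{-3}. \tag{21}$$

Hence the system
$$z_I=P_Iv^L-\sum_{I'\ne I}P_Iz_{I'}$$
is a contraction for the norm $\max_I\|z_I\|$. Its solution satisfies (19). The sum $\sum z_I$ lies in the range of $P$ and has symmetric gradient $Dv^L$ on every ball, so it equals $Pv^L$.

Lemma 4 now gives
$$|\nabla^k\bar w(x)|\preceq\sum_j\langle x-x_j\rangle^{-2-k},\qquad k=0,1.$$
The first bound in (20) follows from (18).

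For the second, integrate the gradient along a segment of length at most $d$. There are $O^*(1)$ centres within distance $d$ of the segment. Each contributes $O^*(1)$, since $\langle\cdot\rangle^{-3}$ has bounded integral over every line. The other centres together contribute $O^*(d^{-2})$. Longer segments are cut into pieces of length at most $d$. ∎

Let $y_i(t)=L\,\Xi_t(y_i(0)/L)$ be the passive trajectories of all the Poisson points, including the deleted ones. Thus $y_i(0)=x_i(0)$ for retained points. At each time, the $y_i(t)$ form a Poisson process of intensity $b^{-1}(\phi\rho_0+8\phi^2\rho_0^2)(t,\cdot/L)$.

**Proposition 10.** *On $\mathcal G$, the configuration is sparse throughout $[0,T]$. For $t,t'\in[0,T]$,*

$$|x_{ij}(t)|\preceq|x_{ij}(t')|,\qquad|x_i(t)-y_i(t)|\preceq\phi L,\qquad|x_{ij}(t)-y_{ij}(t)|\preceq1+|y_{ij}(t)|/d. \tag{22}$$

*Proof.* Suppose the configuration is sparse on $[0,t_0]$. By (10) and (20),
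$$|\dot x_{ij}|\le\Lambda|x_{ij}|+O^*(1).$$
So, for $t,t'\le t_0$,
$$|x_{ij}(t)|\le e^{\Lambda T}\big(|x_{ij}(t')|+O^*(1)\big).$$
Centres that lie in one ball of radius $2d$ at time $t_0$ were therefore initially within $5e^{\Lambda T}d$ of one another. Their number is at most $Ce^{3\Lambda T}m^2\le m^3$.

It follows that the configuration stays sparse until some centre has moved a further distance $d$. The finitely many trajectories are uniformly continuous, so sparsity propagates to $T$. The first bound in (22) follows because $|x_{ij}|\ge2$.

We have $\dot x_i=v^L(x_i)+\bar w(x_i)+O(1/L)$. Gronwall's lemma and (20) give the second bound. Finally, since $|\nabla^2v^L|\le C/L$,
$$|\dot x_{ij}-\dot y_{ij}|\le\Lambda|x_{ij}-y_{ij}|+CL^{-1}|x_i-y_i||y_{ij}|+O^*(1+|x_{ij}|/d).$$
Gronwall's lemma gives the third bound. ∎

## 5. Sums over pairs

Summing over all initial Poisson points, define
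$$Z_2=\sum_{i\ne j}\langle y_{ij}(0)\rangle^{-3},\qquad Z_3=\sum_{i,j,k\text{ distinct}}\langle y_{ij}(0)\rangle^{-3}\langle y_{ik}(0)\rangle^{-3}.$$
Then $\mathbb EZ_2\preceq M$ and $\mathbb EZ_3\preceq\phi M$. By (22), the corresponding sums over the true centres at any time are $\preceq Z_2$ and $\preceq Z_3$.

Call $X$ *small* if $\mathbb E[1_{\mathcal G}|X|]\preceq M/\ell$. Small quantities are $o_{\mathbb P}(M)$, and they remain small after integration in time. Any quantity

$$X\preceq\ell^{-1}Z_2+\ell^9Z_3+N\ell/L \tag{23}$$

is small.

For a Poisson process of intensity $n$ and a symmetric kernel $k$,
$$\operatorname{Var}\sum_{i\ne j}k(y_i,y_j)=2\iint k^2\,dn\,dn+4\int\Big(\int k\,dn\Big)^2dn.$$
If $|k(y,y')|\preceq\ell^3\langle y-y'\rangle^{-3}$, this is $\preceq\ell^6M$. Since $M\ge\phi^{-4}$, symmetrization shows that for every kernel with this bound,

$$\sum_{i\ne j}k(y_i,y_j)-\mathbb E\sum_{i\ne j}k(y_i,y_j)\quad\text{is small.} \tag{24}$$

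In the next two lemmas, the deterministic kernel $k(x,r)$ may depend on $\phi$, $L$ and $t$. All separations that occur are at most $mL/2$.

**Lemma 11 (distant pairs).** *Suppose that $k$ is $C^1$, vanishes for $|r|\le\ell/2$, and satisfies*
$$|k|+|\nabla_xk|+|r||\nabla_rk|\preceq|r|^{-3}\qquad(|r|\le mL).$$
*Then, up to a small error,*
$$\sum_{i\ne j}k(x_i/L,x_{ij})=\frac M{b^2}\iint k(x,r)\rho_0(x)\rho_0(x+r/L)\,dx\,dr .$$

*Proof.* If either $k(x_i/L,x_{ij})$ or $k(y_i/L,y_{ij})$ is nonzero, then $\ell\preceq|y_{ij}|$. By (22), $|x_{ij}-y_{ij}|\preceq|y_{ij}|/\ell$. The two values therefore differ by $O^*(\ell^{-1}|y_{ij}|^{-3})$. Replacing the true trajectories by the passive ones costs $O^*(Z_2/\ell)$.

Every deleted point has an initial neighbour within distance $2$. So restoring the deleted points costs $O^*(Z_3)$. Now apply (24). The quadratic term in the intensity changes the mean by $O^*(\phi M)$. ∎

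**Lemma 12 (nearby pairs).** *Suppose that $k$ is $C^1$ on $\{|r|>2\}$ and vanishes for $|r|\ge\ell$. Suppose also that $|k|+|\nabla_xk|\le C$ and $|\nabla_rk|\le C(1+h^{-p})$, with $p$ as in Lemma 5. Then*
$$\sum_{i\ne j}k(x_i/L,x_{ij})=\frac M{b^2}\iint_{|r|>2} k\,\rho_0^2\,g\,dx\,dr+o_{\mathbb P}(M).$$

*Proof.* Put
$$\hat k(\xi,r)=k(\Xi_t\xi,R_t^\xi r)1_{|r|>2},\qquad \xi_i=x_i(0)/L.$$
We compare each summand with $\hat k(\xi_i,x_{ij}(0))$. By (22) and the bound $|V_\Gamma-\Gamma r|\le C$, both vanish unless $|x_{ij}|\preceq\ell$ throughout $[0,T]$. There are $O^*(\ell^3Z_2)$ such pairs.

*Step 1: isolated pairs.* Discard those pairs for which a third centre comes within distance $\ell^2$ of $x_i$ at some time. By (22), their number is $O^*(\ell^9Z_3)$, which is small.

A remaining pair $\{i,j\}$ is at all times a union of clusters. Let $\tilde z$ be the sum of the fields $z_I$ over all other clusters. Put
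$$\Gamma=\nabla v(t,\Xi_t\xi_i),\qquad f=v^L-\tilde z-\Gamma x.$$
The characterization of $P_{\{i,j\}}$ in Section 2 gives
$$u=(\mathrm{Id}-P_{\{i,j\}})(\Gamma x+f).$$
On $B(x_i,|x_{ij}|+9)$, Lemma 4 and (18) give $|\nabla\tilde z|\preceq\ell^{-6}$, while (22) gives $|\nabla v^L-\Gamma|\preceq\phi$. Thus $|\nabla f|\preceq\ell^{-6}$ there. By Lemma 4,

$$\dot x_{ij}=V_{\Gamma}(x_{ij})+O^*(\ell^{-5}). \tag{25}$$

This estimate is uniform in the gap.

In the next step we also discard the pairs whose initial separation lies in a deterministic set $\mathcal D$. Their expected number is at most $C|\mathcal D|M$. For the other pairs we prove

$$|x_{ij}(t)-R_t^{\xi_i}x_{ij}(0)|\preceq\ell^{-4}. \tag{26}$$

*Step 2, regime (F).* Fix $\eta>0$, and let $\mathcal D=\{2<|r|<2+\eta\}$. By Lemma 6 and compactness, trajectories of (2) that start outside $\mathcal D$ keep a gap of at least $2\eta'>0$ on $[0,T]$. This holds uniformly for $\xi\in\operatorname{supp}\rho^\circ$.

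On $\{h\ge\eta'\}$, both $V_\Gamma$ and $k$ are Lipschitz. Gronwall's lemma applied to (25) keeps $x_{ij}$ in this region and gives (26), with a constant depending on $\eta$. We let $\eta\to0$ after $\phi\to0$.

*Step 2, regime (S).* Here we use (17), which avoids exponentiating a Lipschitz constant that is large near contact. Let $\eta=1/T$ and
$$\mathcal D=\{r:\ |e^{\sigma E}Y(r)|\le\eta\ \text{ for some }\sigma\in[0,2T]\}.$$
Since $e^{\sigma E}$ preserves volume, $|Y(\mathcal D)|\le CT\eta^3$. Hence $\int_{\mathcal D}q\to0$. As $q$ is bounded below away from contact, $|\mathcal D|\to0$.

By (15), the inequality $|Y(r)|\ge\eta/2$ implies
$$h\ge\exp(-C\log^2T)=\phi^{o(1)}.$$
By Lemmas 5 and 8 and by (15), the maps $Y$, $Y^{-1}$, $\beta$ and $k$ have Lipschitz constants $O^*(1)$ in this region. While it remains there, $y(t)=Y(x_{ij}(t))$ satisfies
$$\dot y=\beta(y)Ey+O^*(\ell^{-5}).$$

Introduce the clock $\sigma(t)=\int_0^t\beta(y)\le2T$. Duhamel's formula gives
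$$y(t)=e^{\sigma(t)E}y(0)+O^*(\ell^{-5}).$$
In particular, $y$ never leaves the region. Moreover,
$$t=\int_0^{\sigma(t)}\frac{d\sigma}{\beta(e^{\sigma E}y(0))}+O^*(\ell^{-5}).$$
The clock of the unperturbed trajectory satisfies this identity with no error. The integrand is at least $\frac12$, so the two clocks differ by $O^*(\ell^{-5})$. Since $|y(0)|\preceq\ell$, (26) follows.

*Step 3: averaging.* By (22) and (26), replacing $k$ by $\hat k$ for all pairs that were not discarded costs $O^*(\ell^{-4}\ell^3Z_2)$. Restoring the deleted Poisson points costs $O^*(\ell^3Z_3)$, because $\hat k$ vanishes for $|r|\le2$. Both errors are small.

By (24), the resulting sum equals
$$\frac M{b^2}\iint\hat k(\xi,r)\rho^\circ(\xi)^2\,d\xi\,dr$$
up to a small error. The definition of $g$, and the fact that $\Xi_t$ preserves volume, turn this into the stated integral. ∎

## 6. Proof of Theorem 1

Part (b) is Lemma 12. For the other parts, let $\chi_\ell(r)=\chi(|r|/\ell)$, where $\chi$ is smooth, equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. Put $E_i=Dv(x_i/L)$.

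### The density

Let $\psi_\tau$ solve $(\partial_\tau+v\cdot\nabla)\psi_\tau=0$ with $\psi_t=\psi$. Up to a small error,

$$\sum_i\psi(x_i(t)/L)=\sum_i\psi_0(x_i(0)/L)+\int_0^t\frac1L\sum_i\nabla\psi_\tau(x_i/L)\cdot\bar w(x_i)\,d\tau. \tag{27}$$

Consider the initial sum first. Taken over all Poisson points, it has mean
$$b^{-1}L^3\int(\phi\rho^\circ+8\phi^2(\rho^\circ)^2)\psi_0$$
and standard deviation at most $C(\phi L^3)^{1/2}\le C\phi^{3/2}M$. The deleted points contribute
$$\sum_{i\ne j}1_{|y_{ij}(0)|\le2}\,\psi_0(y_i(0)/L)+O(Z_3).$$
By (24), this is $8b^{-1}M\int(\rho^\circ)^2\psi_0$ up to a small error. The initial sum in (27) is therefore $b^{-1}\phi L^3\int\rho_0(t)\psi$, up to a small error.

For the time integral, write
$$w=\sum_j\Phi_{E_j}(\cdot-x_j)+\sum_Ie_I,\qquad e_I\in\mathcal R_I.$$
By (19), $\|e_I\|\preceq\ell^{-3}$ for singleton clusters and $\|e_I\|\preceq1$ for the others. There are $O^*(\ell^3Z_2)$ clusters of the second kind. By Lemma 4 and (18), the fields $e_I$ contribute
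$$O^*\big(\phi(N\ell^{-3}+\ell^3Z_2)\big)$$
to the integrand. This is small.

Next, $\bar\Phi_E(0)=0$, and for $|r|\ge2$,
$$\bar\Phi_E(r)=5b(1-\chi_\ell(r))W(r)E+O(\ell|r|^{-3}).$$
The remainder contributes $O^*(\ell Z_2/L)$. Apply Lemma 11 to
$$k(x,r)=5bL^{-1}(1-\chi_\ell(r))\,\nabla\psi_\tau(x)\cdot W(-r)Dv(x+r/L).$$
Substitute $r=L(x'-x)$ and remove the cutoff, at a cost $O^*(M\ell/L)$. Since $v_1=W*(5\rho_0Dv)$, the integrand in (27) equals, up to a small error,
$$\frac Mb\int\rho_0\,v_1\cdot\nabla\psi_\tau=\frac Mb\,\frac d{d\tau}\int\rho_1\psi_\tau .$$
This proves (a).

### The stress

Write $f=v^L$, $f'=\zeta^L$ and $E_i'=D\zeta(x_i/L)$. The system for the fields $z_I$ gives the exact identity

$$\langle Pf,Pf'\rangle=\sum_I\langle P_If,P_If'\rangle-\sum_{I\ne I'}\langle P_{I'}f,P_If'\rangle-\sum_{I\ne I'}\langle z_{I'}-P_{I'}f,P_If'\rangle .$$

By (19) and (21), the last sum is $\preceq\sum_I\theta_I^2\preceq\ell^{-3}Z_2$.

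In the first sum, clusters of three or more spheres contain $O^*(\ell^6Z_3)$ centres in total. Each such cluster contributes $O^*(1)$, by Lemma 4. For singletons and pairs, replace $f$ and $f'$ by their affine approximations, at a total cost $O(N\ell/L)$. By (11) and (13), the first sum is, up to a small error,
$$5b\sum_iE_i:E_i'+5b\sum_{0<|x_{ij}|\le\ell}\mathbb J(x_{ij})E_i:E_i' .$$

In the second sum, two singletons contribute
$$-\langle P_if,P_jf'\rangle=25b^2K(x_{ij})E_i:E_j'+O(\ell^{-1}|x_{ij}|^{-3}),$$
by (11). A centre that is not a singleton has a neighbour within distance $\ell$. Hence the sum of $|x_{ij}|^{-3}$ over the pairs with $|x_{ij}|>\ell$ that involve such a centre is $O^*(\ell^3Z_3)$. By (21), we may therefore use the singleton formula for all pairs with $|x_{ij}|>\ell$, up to a small error.

For $\ell/2\le|x_{ij}|\le\ell$, the two pair expressions agree up to $O(\ell^{-1}|x_{ij}|^{-3})$, by Lemma 5. Thus, up to a small error,

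$$
\begin{aligned}
L^3\mathcal S_t(\zeta)={}&5b\sum_iE_i:E_i'+5b\sum_{i\ne j}(\chi_\ell\mathbb J)(x_{ij})E_i:E_i'\\
&+25b^2\sum_{i\ne j}((1-\chi_\ell)K)(x_{ij})E_i:E_j'.
\end{aligned}\tag{28}
$$

We evaluate the three terms up to $o_{\mathbb P}(M)$.

By (a), the first term is
$$5L^3\int(\phi\rho_0+\phi^2\rho_1)Dv:D\zeta.$$

Lemma 12 applies to the second term. By Lemma 5 and (16), uniformly in $(t,x)$,
$$\frac5b\int\chi_\ell\,\mathbb J\,g\,dr=2\mu_2-5\,\mathrm{Id}+O(1/\ell).$$
So the second term is
$$M\int\rho_0^2(2\mu_2-5\,\mathrm{Id})Dv:D\zeta.$$

Lemma 11 applies to the third term. Since $K$ has zero spherical mean, replacing the cutoff by a principal value costs $O^*(M\ell/L)$. By (12), the third term is
$$25M\int\rho_0D\zeta:\mathrm{p.v.}\,K*(\rho_0Dv)=M\int(5\rho_0Dv_1+5\rho_0^2Dv):D\zeta .$$

The three terms add up to $L^3\int(\phi\Sigma_1+\phi^2\Sigma_2):D\zeta$. This proves (c).

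### The velocity

Take $\zeta=G*F$, which is admissible. Then
$$\int F\cdot L^{-1}w(Lx)\,dx=-\mathcal S_t(\zeta),\qquad\int F\cdot v_k=-\int\Sigma_k:D\zeta.$$
So (d) follows from (c). ∎

*Proof of Corollary 3.* Theorem 1 is uniform for $t\le T$, and $\int\rho_0^2$ is constant in time. Replacing $\mu_2$ by $c_{BG}\mathrm{Id}$ therefore changes (c) and (d) by $o(\phi^2)$, by Theorem 2. Replacing $g$ by $q$ changes (b) by at most
$$C\phi^2\int_{|r|>2}|1-q|\,\sup_x|k(x,R_tr)|\,dr.$$
This is $o(\phi^2)$, because $|R_tr|\to\infty$ almost everywhere. ∎
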